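\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}

\title{Stochastically Stable Quasi-Attractors\\ and the Newhouse Phenomenon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ara\'ujo determined the zero-noise limit of a diffeomorphism for which almost every orbit converges to one of countably many stochastically stable attractors. We extend this theorem to arbitrary families of quasi-attractors. The weights of the limit are obtained without any stability assumption, and our hypothesis is necessary and sufficient for them to be the measures of the basins under all reweightings of the noise. We also solve, for real-analytic families, Ara\'ujo's problem on the Newhouse phenomenon. Every generic unfolding of a dissipative quadratic homoclinic tangency has uncountably many parameters at which a return map near the tangency has infinitely many sinks whose basins cover almost every point.
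\end{abstract}

\section{Introduction}

Suppose that a diffeomorphism $f$ of a closed manifold $M$ has many coexisting attractors, and that a small bounded random error is made at each iteration. Where do the random orbits spend their time as the noise disappears, and in what proportions?

For a fixed noise level, the time averages are described by finitely many physical measures. This was proved by Ara\'ujo~\cite{A1} and, under weaker assumptions, by Barrientos, Nakamura, Nakano and Toyokawa~\cite{BNNT}. The main theorem of Ara\'ujo~\cite{A2} treats the zero-noise limit. It assumes that the basins of countably many transitive attractors $\La_i$ cover Lebesgue almost all of $M$, and that each $\La_i$ carries a stochastically stable measure $\mu_i$. The mean sojourn time then tends to $\sum_i{\rm Leb}(W^s(\La_i))\,\mu_i$.

The link between small noise and Conley's theory of pseudo-orbits~\cite{Co} goes back to Ruelle~\cite{R} and Kifer~\cite{Ki}; see also Bahsoun, Hu and Vaienti~\cite{BHV}. We use it to find the exact range of the formula for the weights. Theorem~\ref{thmA} asks only that almost every orbit converge to a quasi-attractor. There may be uncountably many of these, each with a null basin, and no attractor at all. Theorem~\ref{thmB} bounds the weights for an arbitrary diffeomorphism. It also shows that the hypothesis of Theorem~\ref{thmA} is necessary once the law of the noise may depend on the position. These two proofs are short: they combine the trapping argument of~\cite{A2} with Conley's theory and Doob's $h$-transform.

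The main work concerns the case that motivated~\cite{A2}. By Newhouse's theorem~\cite{N,PT}, infinitely many sinks appear when a dissipative homoclinic tangency unfolds. The first problem posed in~\cite{A2} asks whether, at some parameter, the return map near the tangency satisfies the hypotheses of the stability theorem. The difficulty is to account for almost every orbit. The constructions of Newhouse and of Benedicks, Martens and Palmisano~\cite{BMP} do not do this. Even polynomial maps in Newhouse domains can have wandering open sets that converge to no sink~\cite{BB}. Theorem~\ref{thmC} gives a positive answer for every real-analytic generic unfolding.

The closest earlier result is Berger's~\cite{Be}. In two-parameter H\'enon-like families whose Jacobian varies over a wide range, he finds two renormalization domains that together attract almost every bounded orbit. We take from that work the idea of placing two critical values, distinguished by their pasts, in different windows. Here this is done with a single parameter, so that the Jacobian cannot be adjusted, and it is repeated infinitely often. We must then show that the points which enter all the nested domains form a null set. The related question of wandering domains was settled by Ou~\cite{Ou} for the infinitely renormalizable maps of de Carvalho, Lyubich and Martens~\cite{CLM}. Our combinatorics are unbounded, and we argue instead with the degrees of holomorphic discs.

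Analyticity is used throughout that proof, and we leave the following open.

\medskip\noindent{\bf Problem:} \emph{Does Theorem~\ref{thmC} hold for $C^\infty$ families?}\medskip

Section~\ref{statement} states the results, and Section~\ref{stable} proves Theorems~\ref{thmA} and~\ref{thmB}. Sections~\ref{renorm}--\ref{tangency} prove Theorem~\ref{thmC}; they are independent of Section~\ref{stable} and have their own notation.

\section{Statement of the results}\label{statement}

\subsection{Random perturbations and their reweightings}

Let $F=(f_t)$ be a $C^1$ family of diffeomorphisms of $M$, indexed by the unit ball of a Euclidean space, with $f_0=f$. A random orbit of level $\ep$ is a sequence $f_{t_j}\circ\dots\circ f_{t_1}(x)$, where the $t_j$ are independent and uniform in $\{|t|\le\ep\}$. As in~\cite{A2}, $F$ is a \emph{physical random perturbation} if for each small $\ep$ there are $N$ and $\xi>0$ with the following property. For all $x$ and $j\ge N$, the $j$th random iterate of $x$ has an absolutely continuous law, and its possible values include the ball $B(f^j(x),\xi)$. We fix such an $F$.

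\begin{theorem}[{\cite{A1}; see \cite[Section 3]{A2}}]\label{finite}
For each small $\ep$ there are finitely many stationary probability measures $\mu_i^\ep$, called physical, whose supports $S_i$ are disjoint and forward invariant under all $f_t$ with $|t|\le\ep$. Almost every random orbit of any $x$ enters some $S_i$, and its empirical measures then converge to $\mu_i^\ep$. The probability $\alpha_i(x)$ of entering $S_i$ is continuous in $x$.
\end{theorem}

Fix any Borel probability measure $m$ on $M$, for instance the normalized volume. The \emph{mean sojourn times} of $x$ and of the system are
\[
\mu^\ep(x)=\sum_i\alpha_i(x)\mu_i^\ep,\qquad \mu^\ep=\int\mu^\ep(x)\,dm(x).
\]
A \emph{zero-noise limit} is a weak$^*$ accumulation point of $\mu^\ep$ as $\ep\to0$. It is $f$-invariant.

A \emph{reweighting} of $F$ uses the same maps, but at the point $x$ it draws $t$ with a density $p_\ep(x,t)$ relative to the uniform law. We require $p_\ep$ to be continuous, positive, and equal to $1$ for $x\in\bigcup S_i$. Thus $F$ is a reweighting of itself. Random orbits still enter $\bigcup S_i$ (Lemma~\ref{absorb}), so the physical measures are unchanged. The definitions above then apply with the new entrance probabilities.

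\subsection{Stochastically stable quasi-attractors}

An open set $U$ is \emph{trapping} if $f(\overline U)\subset U$, and then $\La=\bigcap_{n\ge0}f^n(U)$ is an \emph{attracting set}. Its basin is $W^s(\La)=\{x:\omega(x)\subset\La\}$. Let $W^c(\La)\supset W^s(\La)$ be the closed set of points from which $\La$ is \emph{attainable}, that is, reached by arbitrarily fine pseudo-orbits. Write $C(x)$ for the chain recurrence class containing $\omega(x)$. A \emph{quasi-attractor} is a chain recurrence class that is an intersection of attracting sets.

\begin{definition}\label{defstable}
A quasi-attractor $C$ is \emph{stochastically stable}, with measure $\mu_C$, if for each weak$^*$ neighborhood $\mathcal V$ of $\mu_C$ there is a neighborhood $U$ of $C$ such that, for all small $\ep$, the physical measures supported in $U$ belong to $\mathcal V$.
\end{definition}

A uniquely ergodic quasi-attractor, such as a sink, is stochastically stable for every $F$, since limits of stationary measures are invariant.

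\begin{maintheorem}\label{thmA}
Assume that
\begin{equation}\label{Q}
C(x)\text{ is a quasi-attractor for $m$-almost every }x.\tag{Q}
\end{equation}
Then the following hold for every reweighting of $F$.
\begin{enumerate}
\item Each zero-noise limit has the form $\mu=\int\nu_{C(x)}\,dm(x)$, where $\nu_C$ is an invariant probability measure on $C$. In particular $\mu(\La)=m(W^s(\La))$ for every attracting set $\La$.
\item If $C(x)$ is stochastically stable for $m$-almost every $x$, then $\mu^\ep(x)\to\mu_{C(x)}$ for $m$-almost every $x$, and
\[
\lim_{\ep\to0}\mu^\ep=\int\mu_{C(x)}\,dm(x).
\]
\end{enumerate}
\end{maintheorem}

The main theorem of~\cite{A2} is the case of item 2 in which $m$ is the volume and the classes are transitive attracting sets. Near such a set there is only one physical measure, so Definition~\ref{defstable} agrees with the one used there.

\begin{maintheorem}\label{thmB}
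Let $f$ be any diffeomorphism and $\La$ an attracting set. Every zero-noise limit $\mu$ of every reweighting of $F$ satisfies
\[
m(W^s(\La))\le\mu(\La)\le m(W^c(\La)).
\]
For some reweighting, all zero-noise limits attain the upper bound. The two bounds coincide for all $\La$ if and only if \eqref{Q} holds. Hence \eqref{Q} is necessary and sufficient for item 1 of Theorem~\ref{thmA} to hold for all reweightings.
\end{maintheorem}

\subsection{Infinitely many sinks}

\begin{maintheorem}\label{thmC}
Let $(\varphi_t)$ be a real-analytic one-parameter family of surface diffeomorphisms. Suppose that at $t=0$ it generically unfolds a quadratic homoclinic tangency $z$ of a periodic saddle whose multipliers satisfy $|\lambda\sigma|<1$. Let $U$ be a neighborhood of $z$. Then every neighborhood of $0$ contains uncountably many $t$ for which there are a closed topological disc $D\subset U$ and $N\ge1$ such that
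\begin{enumerate}
\item $\varphi_t^N(D)\subset{\rm int}\,D$;
\item $\varphi_t^N|D$ has infinitely many hyperbolic periodic sinks;
\item Lebesgue almost every point of $D$ converges to one of them.
\end{enumerate}
\end{maintheorem}

Thus the return map to $D$ satisfies both hypotheses of~\cite{A2}, with infinitely many attractors. The disc need not contain $z$ itself. On a closed surface we may apply Theorem~\ref{thmA} to $f=\varphi_t$, with $m$ the normalized area on $D$. For every physical random perturbation we get $\mu^\ep\to\sum_{i=1}^\infty m(W^s(O_i))\mu_i$, where $\mu_i$ is the invariant measure on the sink orbit $O_i$.

\subsection{Examples}

In the H\'enon family the proof controls the whole plane.

\begin{corollary}\label{henon}
For every sufficiently small $b\ne0$ there are uncountably many $a$ such that $(x,y)\mapsto(a-x^2-by,x)$ has infinitely many sinks, and almost every point with bounded forward orbit converges to one of them.
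\end{corollary}

For an example of Theorem~\ref{thmA} without attractors, take a smooth vector field on the circle whose zero set is a Cantor set $\Gamma$ of positive length. Choose it so that gaps of both signs accumulate on every point of $\Gamma$, and let $f$ be its time-one map. No fixed point is isolated, so there is no transitive attracting set. Every point of $\Gamma$, except the repelling endpoints of the gaps, has arbitrarily small trapping neighborhoods. Hence, for $m={\rm Leb}$,
\[
\mu^\ep\longrightarrow{\rm Leb}|_\Gamma+\sum_{\text{gaps }J}{\rm Leb}(J)\,\delta_{p(J)},
\]
where $p(J)$ is the attracting endpoint of $J$.

\section{Stochastic stability}\label{stable}

We use the following facts from~\cite{Co}. Attracting sets form a countable family, closed under finite intersections. A chain recurrence class that meets an attracting set lies in it. The intersection of the attracting sets containing a class $C$ is the set of points attainable from $C$. In particular attracting sets separate classes, and a quasi-attractor has a basis of trapping neighborhoods.

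\begin{lemma}\label{absorb}
Under a reweighting, almost every random orbit enters $\bigcup S_i$.
\end{lemma}

\begin{proof}
If $y\in S_i$, then $B(f^N(y),\xi)\subset S_i$. So from each point some finite sequence of parameters leads into the interior of $\bigcup S_i$. By compactness there are $n$ and $\eta>0$ such that, under $F$, every point enters $\bigcup S_i$ within $n$ steps with probability at least $\eta$. After reweighting this probability is at least $\eta(\min p_\ep)^n$. The Markov property gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $U$ be a trapping set for $\La$. For small $\ep$ it is trapping for all $f_t$ with $|t|\le\ep$. If $x\in W^s(\La)$, then for small $\ep$ all random orbits of $x$ enter $U$, so $\mu^\ep(x)(\overline U)=1$. If $x\notin W^c(\La)$, then for small $\ep$ none does, so $\mu^\ep(x)(U)=0$. By invariance, $\mu(U)=\mu(\overline U)=\mu(\La)$. Integrating in $x$ and passing to the limit gives both bounds.

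Next put $\alpha=\sum_{S_i\subset\overline U}\alpha_i$. This function is continuous, equals $1$ on $U$, and $\alpha(x)$ is the mean of $\alpha(f_t(x))$. Its zero set is therefore forward invariant under all $f_t$ with $|t|\le\ep$, and contains $B(f^N(y),\xi)$ whenever it contains $y$. Each point of $W^c(\La)$ is joined to $\La$ by a $\xi$-pseudo-orbit of $f^N$: prolong a fine pseudo-orbit of $f$ inside $\La$, and keep every $N$th term. Thus $\alpha$ has a positive lower bound $a_\ep$ on $W^c(\La)$. Define
\[
h=\alpha+\ep a_\ep,\qquad p_\ep(x,t)=h(f_t(x))/h(x).
\]
Since $h$ is constant on each $S_i$, this is a reweighting. Under it $1/h$ is a bounded martingale, equal to $1/(\ep a_\ep)$ on each $S_i\not\subset\overline U$. From $x\in W^c(\La)$ the probability of entering such an $S_i$ is therefore at most $\ep a_\ep/h(x)\le\ep$. So the upper bound is attained.

Finally, we show that $C(x)$ is a quasi-attractor if and only if $x$ lies in none of the countably many sets $W^c(\La)\setminus W^s(\La)$. Suppose that $C(x)$ is a quasi-attractor and $x\in W^c(\La)$. All sufficiently long and fine pseudo-orbits from $x$ end in any given trapping neighborhood of $C(x)$. Each such neighborhood thus meets $\La$. Hence $C(x)\subset\La$ and $x\in W^s(\La)$.

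If $C(x)$ is not a quasi-attractor, some $y\notin C(x)$ is attainable from it. Then $C(x)$ is not attainable from $C(y)$, so some attracting set $\La$ contains $C(y)$ and misses $C(x)$. For this set, $x\in W^c(\La)\setminus W^s(\La)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
List the attracting sets as $\La_n$. Define two maps into sequences of zeros and ones by $\chi=(1_{\La_n})_n$ and $\chi'=(1_{W^s(\La_n)})_n$. Theorem~\ref{thmB}, applied to finite intersections of the $\La_n$, gives $\chi_*\mu=\chi'_*m$. The measure $\mu$ is carried by the chain recurrent set. There the fibers of $\chi$ are the classes, and $\chi'(x)$ is the value of $\chi$ on $C(x)$. Disintegrating $\mu$ over the invariant map $\chi$ proves item 1.

Let $C(x)$ be a stochastically stable quasi-attractor, and let $U$ be a small trapping neighborhood of it. For small $\ep$, the measure $\mu^\ep(x)$ is a convex combination of physical measures supported in $\overline U$. Taking $\mathcal V$ convex in Definition~\ref{defstable}, we get $\mu^\ep(x)\to\mu_{C(x)}$. Dominated convergence completes item 2.
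\end{proof}

\section{Behavior of orbits near the critical point}\label{renorm}

Write $\DD_\rho=\{z\in\mathbb C:|z|<\rho\}$ and $Q_a(x)=a-x^2$. Let $\HH_\delta$ be the class of families $G_a(x,y)=(g(a,x,y),x)$, where $g$ is holomorphic on $\DD_{1000}^3$, is real at real points, and satisfies
\[
|g(a,x,y)-Q_a(x)|\le\delta,\qquad \partial_yg\ne0\ \text{ everywhere}.
\]
An orbit is a sequence with $x_{n+1}=g(a,x_n,x_{n-1})$. Put $b=\sup_{\DD_{10}^3}|\partial_yg|\le\delta$. Harnack's inequality for $-\log|\partial_yg|$ on $\DD_{999}^3$ gives
\begin{equation}\label{jac}
b^{1.05}\le|\partial_yg|\le b\quad\text{on }\DD_{10}^3.
\end{equation}

Let $\alpha(a)$ be the positive fixed point of $Q_a$. Let $a_0=1.8929\ldots$ be the root of $Q_a^3(0)+\alpha(a)$; the derivative of this function at $a_0$ is about $-8.1$. The critical orbit of $Q=Q_{a_0}$ is approximately
\[
0\mapsto1.893\mapsto-1.690\mapsto-0.964\mapsto0.964\mapsto0.964,
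\]
and the fixed point has multiplier $\sigma_0\approx-1.928$. Put
\[
I=[-1.75,1.9],\qquad R=I\times[-2,2].
\]
For small $\delta$ and real $a$ near $a_0$, the map $G_a$ embeds $R$ in its interior.

\begin{theorem}\label{model}
For small $\delta$, every family in $\HH_\delta$ has uncountably many parameters $a$ near $a_0$ at which $G_a|R$ has infinitely many hyperbolic sinks, whose basins cover almost all of $R$.
\end{theorem}

Below, $o(1)$ tends to $0$ with $\delta$, uniformly over the class. The constants in $O(\cdot)$ and $\asymp$ are absolute, and $\asymp$ compares moduli. The auxiliary functions are holomorphic and real at real points. We differentiate estimates by Cauchy's inequalities, shrinking the domain when needed.

\subsection{Rescaling a fold}

The following is a holomorphic version of the usual rescaling near a tangency; compare~\cite{PT,Be}.

\begin{lemma}\label{rescale}
Let $H(t,u,v)=H_0(t,u)+o(1)$ be $O(1)$ on a fixed polydisc about $0$, and suppose that $\partial_vH$ has no zeros. Assume that $H_0=\partial_uH_0=0$ and $\partial_tH_0\asymp\partial_u^2H_0\asymp1$ at the origin. Let $x=c_0+\lambda u$, with real $c_0=o(1)$ and $0<|\lambda|\le1$.

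There is a real point $(t_1,u_1,c)=o(1)$, with $c=c_0+\lambda u_1$, where $H=\partial_uH=0$. With derivatives taken at this point, put
\[
\theta=\partial_vH,\qquad w=2\theta\lambda^2/\partial_u^2H,\qquad\ell=-\theta w/\partial_tH,
\]
and write $t=t_1+\ell A$, $x=c+wX$, $v=c+wX'$. Let $\kappa>0$ satisfy $w=o(\kappa)$ and $\kappa\log|\theta|=o(1)$. For $|A|,|\Xi|\le1000$ and $|wX^2|\le100\kappa$, the equation $H=\theta w\Xi$ has a holomorphic solution
\begin{equation}\label{quad}
X'=A+\Xi-X^2+o(1+|X|^2),\qquad\partial_\Xi X'=1+o(1).
\end{equation}
For bounded $X$ the first error is $O(\theta\log|\theta|)$.
\end{lemma}

\begin{proof}
The point exists because $(H_0,\partial_uH_0)$ has a nondegenerate zero at the origin. We have $\partial_vH=o(1)$, so Harnack's inequality gives $\nabla\log\partial_vH=O(\log|\theta|)$ near the origin. In the stated range, $t-t_1$ and $u-u_1$ are $O(|\theta|^{1/2})$. Hence $\partial_vH=\theta(1+o(1))$ for $|v-c|\le200\kappa$. Taylor's formula gives
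\[
H(t,u,c)=\theta w\,\bigl(X^2-A+o(1+|X|^2)\bigr),
\]
and \eqref{quad} follows. For bounded $X$ all three increments are $O(\theta)$, which gives the last assertion.
\end{proof}

We apply this to locally invertible return maps $T_t$, written in coordinates $(x,\xi)$. Suppose that, for bounded $A,X,X'$, the map $T_t$ sends $(x,H(t,u,v))$ to a point $(v,\xi')$ with $|\xi'|\le\eta|\theta w|$, where $\eta$ is small. Then the chart
\begin{equation}\label{chart}
(X',X)\longmapsto(x,H(t,u,v))
\end{equation}
conjugates $T_t$ to a family in $\HH_{\delta'}$ with parameter $A$, where $\delta'=O(\eta+|\theta\log|\theta||)$. Indeed, the image of $(X',X)$ is $(X'',X')$, with $X''$ given by \eqref{quad}. The Jacobian of the chart is constant up to a factor $1+o(1)$, so the new Jacobian is $1+o(1)$ times that of $T_t$.

\subsection{Passing by the saddle}

For complex $a$ near $a_0$, the map $G_a$ has a saddle near $(\alpha(a),\alpha(a))$, with unstable multiplier $\sigma=\sigma(a)$. Pulling back its nearly vertical local stable manifold along the critical orbit gives a graph $x=s(a,y)$, $|y|\le1$, passing near $(a_0,0)$. Here $s=s_0(a)+o(1)$, where $Q_a^2(s_0(a))=-\alpha(a)$. The function $e(a)=a-s_0(a)$ has a simple zero at $a_0$.

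The Poincar\'e function $\Psi(\zeta)=\lim Q^{i-1}(a_0+\sigma_0^{-i}\zeta)$ satisfies $\Psi(\sigma_0\zeta)=Q(\Psi(\zeta))$ and $\Psi'(0)\ne0$. Consider the backward orbits
\[
0,\ 1.376,\ 0.719,\ 1.083,\dots\qquad\text{and}\qquad 0,\ -1.376,\ 1.808,\ 0.291,\ 1.266,\dots,
\]
continued by the positive inverse branch of $Q$. Both converge to $\alpha(a_0)$. They are therefore the sequences $\Psi(\zeta_\pm/\sigma_0^j)$, $j\ge0$, for two simple real zeros $\zeta_+$ and $\zeta_-$ of $\Psi$.

\begin{lemma}\label{passage}
Let $\Psi_i(a,y,\zeta)=x_i$ for the orbit with $x_0=y$ and $x_1=s(a,y)+\sigma^{-i}\zeta$. As $(\delta,a,i)\to(0,a_0,\infty)$, we have $\Psi_i\to\Psi(\zeta)$, uniformly for $|y|\le1$ and $\zeta$ in a fixed neighborhood of $\{0,\zeta_+,\zeta_-\}$. The points $x_1,\dots,x_i$ approach the set formed by the critical orbit and the points $\Psi(\zeta/\sigma_0^j)$, $j\ge0$.
\end{lemma}

\begin{proof}
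The orbit $\bar x_j$ with $\zeta=0$ tends to the saddle at a uniform rate $\vartheta^j$, with $\vartheta<1$. Put $d_j=x_j-\bar x_j$ and $m_j=d_{j+1}/d_j$. Then $m_j=P_j+P_j'/m_{j-1}$, without the last term for $j=1$. Here $P_j$ and $P'_j$ are averages of $\partial_xg$ and $\partial_yg$ between the two orbits. The multiplier $\sigma$ satisfies the same relation at the saddle. As long as $d_j$ is small, we get $|m_j|\ge3/2$ and
\[
|m_j-\sigma|\le O(\vartheta^j+|d_j|)+\tfrac12|m_{j-1}-\sigma|.
\]
So $\sum|m_j-\sigma|$ is bounded and $d_j\asymp\sigma^{j-i}\zeta$. This remains valid for $j\le i-N$, if $N$ is large. Moreover $\prod_{j=N}^{i-N}(m_j/\sigma)\to1$ uniformly as $N\to\infty$. For fixed $N$, the first $N$ ratios tend to the derivatives of $Q$ along the critical orbit, and the last $N$ iterates tend to $Q^N$. Letting $N\to\infty$ proves the lemma.
\end{proof}

For large $i$, let $\zeta_i^\pm(a,y,v)$ be the solution of $\Psi_i=v$ near $\zeta_\pm$. It is defined on a fixed polydisc about $(a_0,0,0)$, and $\partial_v\zeta_i^\pm\asymp1$ there.

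A \emph{passage} is a time $n$ with $|x_n|<10^{-3}$ and $|x_j|\le3$ for $n-3\le j<n$. Its \emph{height} is $\tau=x_{n+1}-s(a,x_n)$, so that $x_{n+i}=\Psi_i(a,x_n,\sigma^i\tau)$. It has \emph{type $+$} if $x_{n-1}$ is near $1.376$. It has \emph{type $-$} if $x_{n-1}$ is near $-1.376$ and $x_{n-2}$ is near $1.808$. The other preimage of $-1.376$ is $-1.808\notin I$. So after two iterates in $R$ every passage has one of these types; this is the reason for our choice of $a_0$.

Let $k_\pm(a,x)$ be the height of the passage of type $\pm$ with $x_n=x$, $\operatorname{Re}x_{n-2}>0$ and $x_{n-3}=0$. Then $k_\pm=e(a)-x^2+o(1)$. With $x_n$ fixed, a change in $x_{n-2}$ changes $x_{n-1}$ by $O(b)$ times as much. For type $-$, moreover, $x_{n-2}$ is determined up to $O(b)$. Therefore
\begin{equation}\label{clusters}
\tau=k_+(a,x_n)+O(b^2)\ \text{ for type }+,\qquad
\tau=k_-(a,x_n)+O(b^3)\ \text{ for type }-.
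\end{equation}
For arbitrary $|x_{n-1}|\le3$ we still have $\tau=k_+(a,x_n)+O(b)$.

\subsection{Separating the two critical values}

Put $L=\log(1/b)$ and $\kappa=L^{-2}$.

\begin{proposition}\label{twin}
For small $\delta$ there are two disjoint parameter intervals, within $o(1)$ of $a_0$, each affinely parametrized by $A'\in[-1000,1000]$. For each of them there are real numbers $c_\pm,w_\pm,K$ with $|K|\le200$ and
\[
c_+=o(1),\quad c_--c_+=o(w_+),\quad b^{0.53}\le|w_+|\le b^{0.5},\quad w_-\asymp w_+^2/L,
\]
such that the following holds at each of its parameters. Write $X=(x-c_+)/w_+$, $Y=(x-c_-)/w_-$ and $X_c=(c_--c_+)/w_+$.
\begin{enumerate}
\item Both $k_+(a,c_+)$ and $\partial_xk_+(a,c_+)$ are $O(w_+)$.
\item A passage of type $+$ with $|w_+X^2|\le100\kappa$ leads to a passage of type $+$ with $X'=h_+(X)+O(b^{0.8})$, where
\[
h_+(X)=A-X^2+o(1+|X|^2),\qquad A\in[0,1/5].
\]
In between, a real orbit has no coordinate in $[-1.5,-1.2]$.
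\item A passage of type $-$ with $|w_+X^2|\le100\kappa$ leads to a passage of type $+$ with $X'=h_0(X)+O(b^{0.8})$, where
\[
h_0(X)=A+K-X^2+o(1+|X|^2),\qquad h_0'(X_c)=O(b^{0.4}).
\]
\item A passage of type $-$ with $|w_-Y^2|\le100\kappa$ leads to a passage of type $-$ with $Y'=h_-(Y)+O(b^{0.8})$, where
\[
h_-(Y)=A'-Y^2+o(1+|Y|^2).
\]
\item In the charts $(X',X)$ and $(Y',Y)$, the returns of items 2 and 4 form families in $\HH_{L^{-1/2}}$, with parameters $A$ and $A'$. The Jacobian of the second is at most $b^{100}$ in modulus.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The first window.} Let $(a_*,x_*)$ be the real solution of $k_+=\partial_xk_+=0$ near $(a_0,0)$. Put $\Delta=k_--k_+$ and $\Delta_*=\Delta(a_*,x_*)$. The function $\Delta$ is an integral of $\partial_yg$ over a segment of length about $2.75$. By \eqref{jac}, $\Delta=O(b)$ and $2b^{1.05}\le|\Delta_*|\le3b$. Hence
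\begin{equation}\label{Delta}
\Delta=\Delta_*(1+o(1))\quad\text{within distance $b^{0.1}$ of }(a_*,x_*).
\end{equation}

Take $q$ with $\sigma(a_*)^{-2q}\asymp\Delta_*$. A passage of height $k_++\xi$ lands at $v$ after $q$ iterates if
\[
\xi=H_+(a,x,v):=\sigma(a)^{-q}\zeta_q^+(a,x,v)-k_+(a,x).
\]
Since $H_+=x^2-e(a)+o(1)$, Lemma~\ref{rescale} applies with $t=a-a_0$ and $u=x$. It gives $c_+,\theta_+,w_+$ and a parameter $A$. Its base point is within $O(1.5^{-q})$ of $(a_*,x_*)$, so $\sigma^q\sim\sigma(a_*)^q$ there. Consequently
\[
w_+\sim\theta_+\sim\frac{\sigma(a_*)^{-q}}{\Psi'(\zeta_+)},\qquad
a-a_*\sim\frac{\sigma(a_*)^{-q}\zeta_+}{e'(a_0)},\qquad c_+-x_*=O(w_+)
\]
for bounded $A$. This gives item 1.

Put $K=\Delta_*/(\theta_+w_+)$. Since $\sigma_0^2<4$, two consecutive values of $q$ give $10\le|K|\le200$. Their windows lie on opposite sides of $a_*$. Fix either of them. Then $b^{1.05}=O(w_+^2)$, and the stated bounds on $w_+$ hold. By \eqref{clusters} and \eqref{Delta}, the quantity $\Xi=\xi/(\theta_+w_+)$ is $O(b^{0.9})$ for type $+$ and $K+o(1)$ for type $-$. Let $h_+$ and $h_0$ be the returns from the exact heights $k_+$ and $k_-$. Formula \eqref{quad} and Lemma~\ref{passage} give items 2 and 3, except for the choice of $A$ and the bound on $h_0'$.

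\emph{A route back to type $-$.} The second critical value returns near $X=A+K$ and then escapes under $Q_A$. For $|A|\le1$ and $|X|\ge4$, define locally
\[
\LL(A,X)=\tfrac12\log X^2+\sum_{i\ge0}2^{-i-1}\log\bigl(1-A/Q_A^i(X)^2\bigr),
\]
with the branch that is real at real points. The series is bounded by $2|A|/|X|^2$. By Cauchy's inequalities, $\partial_X\LL\asymp1/X$ and $|\partial_A\LL|\le\frac12|\partial_X\LL|$ when $|A|\le0.2$ and $|X|\ge9.8$. So $\gamma(A)=\LL(A,A+K)$ satisfies $\gamma\asymp\gamma'\asymp1$ on $[0,0.2]$. We can therefore choose $A_0\in[0.05,0.15]$ and an integer $j$ with
\begin{equation}\label{choice}
1+2\eta_1\le\frac{2^j\gamma(A_0)}{\log(1/|w_+|)}\le2-2\eta_1,
\end{equation}
where $\eta_1>0$ is absolute. In particular $2^j\asymp L$.

Start from a passage with coordinate $X_1$ and height $k_++\theta_+w_+\Xi_1$. Let $(A,X_1)$ range over a small fixed polydisc about $(A_0,A_0+K)$, and let $|\Xi_1|\le b^{1/2}$. The successive returns satisfy $X_{i+1}=(A-X_i^2)(1+o(1))$. Taking logarithms gives
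\[
2^{-i}\log X_i^2=\LL(A,X_1)+o(1)+O(2^{-i}).
\]
By \eqref{choice} and induction, $|w_+X_i^2|\le\kappa$ for $i<j$, so all these returns are defined. We also get $|w_+|^{1-\eta_1}\le|w_+X_j|^2\le|w_+|^{\eta_1}$. By item 1, the height of the $j$th passage is $\tau_j=-(1+o(1))w_+^2X_j^2$.

Since $\sigma<0$, there is $n\asymp L$ such that $\sigma^n\tau_j/\zeta_-\in[1,4]$ at the center $(A_0,A_0+K,0)$. Over the polydisc, $\sigma^n$ varies by a factor $1+o(1)$. Thus
\[
2^{-j}\log(\sigma^n\tau_j/\zeta_-)=\LL(A,X_1)-\gamma(A_0)+o(1).
\]
After $n$ more iterates the orbit has a passage of type $-$ at $v$, provided that this expression equals $2^{-j}\log\bigl(\zeta_n^-(a,c_++w_+X_j,v)/\zeta_-\bigr)$. The latter is $o(1)$, and its $v$-derivative is $\asymp1/L$. The implicit function theorem solves this equation as
\[
X_1=Z(A,\Xi_1,v)=Z_0(A)+o(1),\qquad\partial_vZ\asymp1/L,\qquad\partial_{\Xi_1}Z=O(b^{-1/2}).
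\]
Here $\LL(A,Z_0(A))=\gamma(A_0)$, so $Z_0(A_0)=A_0+K$ and $|Z_0'|\le1/2$.

\emph{The second window.} Now start from a passage with coordinate $X$ and height $k_-+\theta_+w_+\xi$, with $(A-A_0,X,\xi)$ in a small fixed polydisc. After $q$ iterates we have
\[
X_1=A+K+\xi-X^2+o(1),\qquad\Xi_1=O(b^{0.9}).
\]
The equation $X_1=Z(A,\Xi_1,v)$ is solved by
\[
\xi=H_-(A,X,v)=X^2+Z_0(A)-A-K+o(1),\qquad\partial_vH_-\asymp1/L.
\]
Apply Lemma~\ref{rescale} with $t=A-A_0$, $u=X$, $c_0=c_+$ and $\lambda=w_+$. It gives $c_-=c_++o(w_+)$, $\theta_-\asymp1/L$, $w_-\asymp w_+^2/L$ and a parameter $A'$. Throughout this window $A=A_0+o(1)$. By \eqref{clusters}, every passage of type $-$ has
\[
\frac{\xi}{\theta_-w_-}=O(b^3L^2/w_+^4)=O(b^{0.8}).
\]
This proves item 4. The chart \eqref{chart} then gives item 5. For the Jacobian, note that $(x,\xi)$ are coordinates of constant Jacobian on the points $(x_{n+1},x_n)$, and that the return time $jq+n$ tends to infinity.

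Finally, differentiate $X_1=Z(A,\Xi_1,v)$ with respect to $X$ along $\xi=H_-$, at the base point where $H_-=\partial_XH_-=0$. We obtain $h_0'(X_c)=\partial_{\Xi_1}Z\cdot\partial_X\Xi_1=O(b^{0.4})$. This bound holds throughout the window, where $A$ varies by $O(b)$.
\end{proof}

The first return map is $C^1$ close to $(X',X)\mapsto(A-X'^2,X')$. It therefore has a hyperbolic attracting fixed point, which we call \emph{the sink}. This attracts every real orbit with a passage of type $+$ at which $|X|\le1/2$.

Suppose that $A'=a_0+o(1)$. Each of the two return maps also has a saddle, coming from the negative fixed point of its quadratic map. We record a simple consequence of the real quadratic dynamics.
\begin{itemize}
\item[(S)] A real orbit that remains forever in $1/2<|X|\le3$ under the first return map, or in $1.9\le|Y|\le3$ under the second, converges to the corresponding saddle.
\end{itemize}
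Indeed, if the modulus of the coordinate is not close to that of the negative fixed point, the orbit leaves this range in bounded time. So it stays near the saddle and lies on its stable manifold.

\section{The basins of the sinks}\label{basins}

We prove Theorem~\ref{model}. Apply Proposition~\ref{twin} to the given family, then to the second family of item 5, and so on. We obtain families of \emph{level} $\nu=0,1,\dots$, with
\begin{equation}\label{levels}
b_{\nu+1}\le b_\nu^{100},\qquad\delta_\nu\le|\log\delta|^{-1/2}.
\end{equation}
Thus the proposition applies at every level, with uniformly small errors. There are two choices of interval at each level, and the nested intervals determine uncountably many parameters. Fix one of them. At each level the parameter is $a_0+o(1)$, and the chart sends the next box $R$ into the current one. The sink of level $\nu$ lies in the box of level $\nu$. It is outside the next box, since it has no passage of type $-$. So there are infinitely many sinks.

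It remains to show that they attract almost every point. In the next subsection we work at one level and put
\[
r=b^{1/40}.
\]

\subsection{Following holomorphic discs}

Consider orbits $(x_j(s))$ that depend holomorphically on $s$ and are real for real $s$. A \emph{piece} at time $n$, of radius $\rho$, about a real point $s_0$ is a simply connected domain $W\ni s_0$, symmetric about the real axis, such that
\begin{itemize}
\item $x_n$ maps $W$ properly onto the disc of center $x_n(s_0)$ and radius $\rho$;
\item $|x_j|\le3$ on $W$ for $n-3\le j\le n$, and $(x_{n-2},x_{n-3})\in R$ for real $s\in W$.
\end{itemize}
Its \emph{degree} is the degree of $x_n$. A piece of degree one is \emph{univalent}. If $n$ is a passage throughout $W$, its type is constant on $W$ by connectedness.

Write $(n,\rho)\to(n',\rho')$ if every piece about $s_0$ with the first data contains a piece about $s_0$ with the second data and no larger degree. Taking components of preimages shows that $(n,\rho)\to(n,\rho')$ for $\rho'\le\rho$.

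\begin{lemma}\label{rouche}
Suppose that $x_{n'}=h(x_n)+e$ on each piece at time $n$ of radius $\rho$, where $h$ is holomorphic on the image disc and
\[
|h'/D-1|\le1/10,\qquad|e|\le|D|\rho/100
\]
for a constant $D$. If the intermediate coordinates are bounded by $3$, then $(n,\rho)\to(n',\frac34|D|\rho)$.
\end{lemma}

\begin{proof}
The function $x_{n'}-x_{n'}(s_0)$ differs from $D(x_n-x_n(s_0))$ by less than $|D|\rho/8$. Apply Rouch\'e's theorem on $\{|x_n-x_n(s_0)|<0.9\rho\}$. Each value of modulus less than $\frac34|D|\rho$ is taken there as many times as the degree of the piece, and is not taken on the boundary. The component of the preimage that contains $s_0$ is simply connected by the maximum principle. It is the required piece.
\end{proof}

The bound on the intermediate coordinates will always be clear from the itinerary.

\begin{lemma}\label{exit}
There are constants $\varrho_0\le10^{-3}$, $\eta_0$ and $c_1$ such that, if $d=|x_n(s_0)-c_+|\in[b^{1/3},\eta_0]$ and $r^2\le\varrho\le\varrho_0$, then for some $n'$
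\[
(n,\varrho d)\to\Bigl(n',\,c_1\varrho\,\frac{d^2}{d^2+|w_+|}\Bigr).
\]
\end{lemma}

\begin{proof}
On the disc of radius $\varrho d$ we have $k_+=O(d^2+|w_+|)$ and $\partial_xk_+=-(2+o(1))(x-c_+)$. Choose $i$ so that $|\sigma|^i(d^2+|w_+|)$ is within a factor $2$ of a small constant. If $\eta_0$ is small, then $i$ is large and Lemma~\ref{passage} applies near $\zeta=0$. We get
\[
x_{n+i}=h(x_n)+O(\sigma^ib),\qquad h(x)=\Psi_i(a,x,\sigma^ik_+(a,x)).
\]
Take $D=-2\Psi'(0)\sigma^i(x_n(s_0)-c_+)$. Then $D\asymp d/(d^2+|w_+|)$ is large, while $\partial_y\Psi_i=O(1)$. So $|h'/D-1|\le1/10$ for small constants. Since $b=o(\varrho d^2)$, Lemma~\ref{rouche} applies.
\end{proof}

Call a time $n$ \emph{deep} if $|x_n(s_0)-c_+|\le r^4$.

\begin{lemma}\label{free}
There is a constant $\rho_0\le10^{-2}$ such that, for $r\le\rho\le\rho_0$, either $(n,\rho)\to(n',2\rho)$ for some $n'$, or $(n,\rho)\to(n',r^2)$ for some deep $n'$.
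\end{lemma}

\begin{proof}
The disc $\DD_{1/2}$ contains no postcritical point of $Q$, and the inverse branches of $Q^i$ on it are uniformly bounded. So there is $c_0>0$ such that $|(Q^i)'(x)|\ge2c_0$ whenever $|Q^i(x)|<1/4$. Fix a small $\eta>0$. All periodic orbits of $Q$ are repelling, so $Q$ is uniformly expanding on orbits that avoid $(-\eta,\eta)$, by Ma\~n\'e's theorem~\cite{Ma}. Hence there is $N$ such that, for each $x\in I$, some $i\le N$ satisfies $|(Q^i)'(x)|\ge4$ or $|Q^i(x)|<\eta$.

Take this $i$ for $x=x_n(s_0)$, and let $h(x)$ be the first coordinate of $G_a^i(x,0)$. Then $h=Q^i+o(1)$ and $x_{n+i}=h(x_n)+O(b)$. For small $\rho_0$, Lemma~\ref{rouche} gives radius $2\rho$ in the first case. In the second it gives radius $c_0\rho$, at a time with $d\le2\eta$. If this time is deep, reduce the radius to $r^2$. Otherwise $d^2\ge|w_+|$, and Lemma~\ref{exit} gives radius at least $\frac12c_1\min(\varrho_0,c_0\rho/(2\eta))$. This exceeds $2\rho$ if first $\eta$ and then $\rho_0$ are chosen small.
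\end{proof}

\begin{lemma}\label{deep}
Let $n$ be deep. Suppose that the orbit of $s_0$ converges neither to the sink nor to a saddle in {\rm(S)}. Then one of the following holds.
\begin{enumerate}
\item $(n,r^3)\to(n',r)$ for some $n'$.
\item (Capture.) The passage $n$ has type $-$ and $|Y(s_0)|\le2$. Moreover $(n,r^3)\to(n',\varrho_0|w_-|)$ for a passage $n'$ of type $-$ at which $|Y(s_0)|<1.9$.
\end{enumerate}
\end{lemma}

\begin{proof}
All radii below are expressed through the values of $X$ and $Y$ at $s_0$.

First consider a piece at a passage of type $+$ with $w_+X=o(1)$. Suppose that it has radius $\varrho|X|$ in the coordinate $X$, where $L^{-4}\le\varrho\le\varrho_0$. By assumption $|X|>1/2$. If $|w_+X^2|\le\kappa$, apply Lemma~\ref{rouche} to $h_+$, with $D=-2X$. At the next return we get radius $\frac32\varrho X^2\ge\varrho|X'|$, and we can repeat. By (S), and because $|X|$ grows once it exceeds $3$, we eventually have $|w_+X^2|>\kappa$. Then $d=|w_+X|$ is still $o(1)$, and $d^2>\kappa|w_+|\ge b^{2/3}$. Lemma~\ref{exit} gives radius at least $c_1\varrho\kappa/2\ge r$. This proves alternative 1 for type $+$.

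Now let $n$ have type $-$. If $|Y|<1.9$, we have capture with $n'=n$. Otherwise start with radius $\varrho_0|Y|$ in the coordinate $Y$. While $|Y|\ge1.9$ and $|w_-Y^2|\le\kappa$, the same argument with $h_-$ gives radius at least $\varrho_0\max(1,|Y'|)$. By (S) this process stops. If it stops with $|Y|<1.9$, we have capture; the initial value had $|Y|\le2$, because larger values increase.

Otherwise it stops with $|w_-Y^2|>\kappa$ and $w_-Y=o(1)$. If also $|w_+X^2|>\kappa$, apply Lemma~\ref{exit} with $\varrho=\varrho_0/2$. In the remaining case put $z=X-X_c$. The radius in the coordinate $X$ is $\varrho_0|z|$, and
\[
z^2>\kappa|w_-|/w_+^2\asymp L^{-3}.
\]
Since $h_0''=-2+o(1)$ and $h_0'(X_c)=O(b^{0.4})$, Lemma~\ref{rouche} applies to $h_0$ with $D=-2z$. It gives a passage of type $+$ with radius $\frac32\varrho_0z^2$ and $X'=O(1+z^2)$. This radius is at least $L^{-4}|X'|$, so the first part of the proof applies.
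\end{proof}

\begin{lemma}\label{holes}
\begin{enumerate}
\item Each of the two intervals $c_+\pm[r^2/8,r^2/2]$ contains an interval $T$ of length $\asymp r^2|w_+|$ such that $T\times[-3,3]$ lies in the basin of the sink. No later coordinate of these orbits lies in $[-1.5,-1.2]$.
\item Each interval of length $\rho_0/2$ with an endpoint in $I$ contains an interval $T$ of length $\asymp|w_+|$ such that $T\times[-3,3]$ lies in that basin.
\end{enumerate}
\end{lemma}

\begin{proof}
On an interval of item 1, $k_+=-(1+o(1))(x-c_+)^2$ varies by a factor close to $16$. So for some $i$, with $\sigma^i\asymp r^{-4}$, the values of $\sigma^ik_+$ cover a fixed neighborhood of $\zeta_+$. There $\Psi_i(a,x,\sigma^ik_+)$ has derivative $\asymp r^{-2}$ and takes the value $c_+$. The second coordinate changes the result by $O(br^{-4})=o(w_+)$. Thus an interval of the stated length leads to passages of type $+$ with $|X|\le1/2$. Lemma~\ref{passage} and Proposition~\ref{twin} give the claim about later coordinates.

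For item 2, recall that $Q$ is postcritically finite and has no attracting cycle, so the preimages of $0$ are dense in $[-1.95,1.95]$. Some iterate of a given interval thus covers a one-sided neighborhood of $\alpha(a_0)$, and a later iterate covers $+\sqrt{a_0}$. By compactness, the middle half of our interval contains a point sent to $+\sqrt{a_0}$ and then to $0$ in bounded time, with derivative $\asymp1$. For $G_a$ the corresponding iterate is $C^1$ close to this one, and depends on the second coordinate by $O(b)$. We conclude as before.
\end{proof}

The piece at time $n'$ in alternative 2 of Lemma~\ref{deep} will be called a \emph{capture piece}.

\begin{lemma}\label{next}
There are constants $c_2,c_3>0$ with the following property. A capture piece of degree $k$ contains a piece of the next level about the same point, of radius $c_2$ and degree at most $8k$. If $k=1$, it also contains a univalent piece of the next level, of radius $c_3$, lying over $\{|Y-Y(s_0)|<\varrho_0/2\}$.
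\end{lemma}

\begin{proof}
The orbit of the next level starts at $(Y',Y)=(Q(Y)+o(1),Y)$. For real $s$ this point is in $R$, since $|Y|\le1.901$. Two iterates later its first coordinate is $Q^3(Y)+o(1)$. By compactness there is a uniform $c_2$ such that $|Q^3-Q^3(Y(s_0))|\ge2c_2$ on some circle about $Y(s_0)$ of radius less than $\varrho_0$. Since $Q^3$ has degree $8$, Rouch\'e's theorem gives the first claim. For the second, use a disc of definite size with real center, at a definite distance from the critical points of $Q^3$.
\end{proof}

\subsection{Measuring the remaining orbits}

The stable manifolds of the saddles in (S), over all levels, form a countable union of curves and have zero area. Fix $y\in[-2,2]$. Let $E$ be the set of $s\in I$ such that the orbit of $(s,y)$ converges to none of our sinks and saddles. By Fubini's theorem it suffices to prove that $E$ is null. Let $E^*\subset E$ be the set of its density points.

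From now on, a piece of level $\nu$ is a domain in $\DD_3$ carrying orbits of level $\nu$ which, for real $s$, represent part of the orbit of $(s,y)$ through the charts. A \emph{run} starts from a piece of radius $r=r_\nu$ about a point of $E$ and applies Lemma~\ref{free} repeatedly. When the radius reaches $\rho_0$, we record a piece of radius $\rho_0$ and continue from radius $\rho_0/2$. At a deep time given by that lemma, we record the piece of radius $r^2$, reduce its radius to $r^3$, and apply Lemma~\ref{deep}. The run stops only at a capture.

For a piece $W$ of radius $\rho$ and degree at most $k$, let $\phi:\DD_1\to W$ be a real Riemann map with $\phi(0)=s_0$. Then
\[
\beta=(x_n\circ\phi-x_n(s_0))/\rho
\]
is a real Blaschke product with $\beta(0)=0$. Factoring $(\beta-v)/(1-\bar v\beta)$ gives the following.
\begin{itemize}
\item[(B)] The preimage under $\beta$ of a pseudo-hyperbolic disc of radius $t$ is covered by $k$ pseudo-hyperbolic discs of radius $t^{1/k}$.
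\end{itemize}
In particular, the component of $\{|\beta|\le3/4\}$ containing $0$ lies in $\DD_{u_k}$, for some $u_k<1$ depending only on $k$.

\medskip\noindent\emph{Step 1: every run of a point of $E^*$ stops.}
An infinite run records infinitely many nested pieces of degree at most some $k$. Each lies in the set $\phi(\DD_{u_k})$ of the preceding one, so their diameters tend to zero by the Schwarz lemma. Since $\beta(1)=\pm1$, the set $\beta([0,u_k])$ contains $[0,3/4]$ or $[-3/4,0]$. It therefore contains the rescaled copy of an interval $T$ from Lemma~\ref{holes}. On $[0,u_k]$ the derivative of $\beta$ is bounded, and $\phi$ has bounded distortion by Koebe's theorem. So a definite proportion of $\phi([0,u_k])$, depending only on $k$ and the level, lies outside $E$. Thus $s_0$ is not a density point.

\medskip\noindent\emph{Step 2: $E^*$ is sparse in a univalent piece.}
Let $W$ be univalent, of radius $\rho\ge4r$. Let $J\subset J'$ be its real intervals over the concentric discs of radii $\rho/2$ and $3\rho/4$. We claim that
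\begin{equation}\label{sparse}
|E^*\cap J|\le|J|/2.
\end{equation}
Each $s\in E^*\cap J$ has a univalent piece of radius $r$ with real part in $J'$. By Step 1 its run stops. So there are a passage $n$ of type $-$ with $|x_n(s)-c_-|\le2|w_-|$, and a univalent piece of radius $r^2$ about $s$ at that time. Let $V$ be the component of $\{s'\in J':|x_n(s')-c_+|<0.6r^2\}$ containing $s$. The map $x_n$ sends $V$ onto the whole interval with bounded distortion.

Let $P\subset V$ be the set where $|x_n-c_-|\le2|w_-|$. Let $P'\subset V$ be the preimage of one fixed interval $T$ from item 1 of Lemma~\ref{holes}. Then $s\in P$ and
\[
\frac{|P|}{|P'|}=O\Bigl(\frac{w_-}{r^2w_+}\Bigr)=O(b^{0.45}).
\]
For a point of $P'$, the time $n-1$ is the last at which its coordinate lies in $[-1.5,-1.2]$. Such a point determines $n$, and hence $V$. So the intervals $P'$ for distinct pairs $(n,V)$ are disjoint, and $\sum|P|=O(b^{0.45})|J'|$. Since $|J'|\asymp|J|$, we get \eqref{sparse}.

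\medskip\noindent\emph{Step 3: the degrees grow slowly.}
Put $k_\nu=8^{\nu+1}$. Every $s\in E^*$ has a piece $W_\nu(s)$ of level $\nu$, of radius $c_2$ and degree at most $k_\nu$. For $\nu=0$ this follows from the proof of Lemma~\ref{next}, with $s$ in the role of $Y$. For larger $\nu$ it follows from Step 1 and that lemma. By \eqref{levels},
\begin{equation}\label{fast}
k_\nu^2\,r_\nu^{1/k_\nu}\longrightarrow0.
\end{equation}
Before each capture the radius is reduced from $r_\nu^2$ to $r_\nu^3$. By (B), a run of level $\nu$ and degree at most $k_\nu$ therefore ends in a piece of diameter $O(k_\nu r_\nu^{1/k_\nu})$. In particular the diameter of $W_\nu(s)$ tends to zero.

\medskip\noindent\emph{Step 4: conclusion.}
Call a real point \emph{$\nu$-regular} if it has a univalent piece of level $\nu$ and radius $r_\nu$. Suppose that $s\in E^*$ is $\nu$-regular for infinitely many $\nu$. Its runs end in univalent capture pieces whose diameters tend to zero. Each contains the univalent piece of radius $c_3$ given by Lemma~\ref{next}. By \eqref{sparse} and Koebe's theorem, an absolute proportion of the real interval over $\{|Y-Y(s)|<\varrho_0/2\}$ lies outside $E^*$. This is impossible at a density point.

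Hence $E^*=\bigcup_lE_l$, where $E_l$ consists of the points of $E^*$ that are $\nu$-regular for no $\nu\ge l$. Let $s\in E_l$, and take $\phi$ and $\beta$ for $W_\nu(s)$. For $u\in[-1/2,1/2]$ we have $|\beta(u)|\le1/2$. The point $\phi(u)$ is $\nu$-regular unless $\beta(u)$ is within $r_\nu/c_2$ of a critical value of $\beta$. There are fewer than $k_\nu$ critical values. By (B), the exceptional $u$ have measure $O(k_\nu^2r_\nu^{1/k_\nu})$.

By \eqref{fast} and Koebe's theorem, the relative outer measure of $E_l$ in $\phi([-1/2,1/2])$ tends to zero. These intervals shrink to $s$. So no point of $E_l$ is a point of outer density one, and $E_l$ is null. Thus $E$ is null, and Theorem~\ref{model} is proved.\qed

\section{Homoclinic tangencies}\label{tangency}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Passing to an iterate, assume that the saddle is fixed, with $|\lambda|<1<|\sigma|$. Choose $\eta>0$ so small that $|\sigma|-\eta>1$ and
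\begin{equation}\label{diss}
(|\lambda|+\eta)(|\sigma|+\eta)^2<|\sigma|-\eta.
\end{equation}
Take analytic coordinates $(u,v)$, depending analytically on $t$, in which the local unstable and stable manifolds are $\{v=0\}$ and $\{u=0\}$. Extend the family to small complex $t$ and to a small complex bidisc.

We use Shilnikov's cross form~\cite{Sh}. For given $v_0$ and $u_n$ there is a unique orbit segment of length $n$ in the bidisc. It is found by the contraction principle, solving for $u$ backwards and for $v$ forwards. Its other endpoint coordinates $u_0=U_n(t,v_0,u_n)$ and $v_n=V_n(t,v_0,u_n)$ are holomorphic. Put $\omega=(|\sigma|-\eta)^{-n}$. Invariance of the axes and of a narrow horizontal cone gives
\[
U_n=O(\omega),\qquad V_n=O((|\lambda|+\eta)^n),\qquad|\partial U_n/\partial u_n|\ge(|\sigma|+\eta)^{-n}.
\]

Let $(u^*,0)$ and $(0,v^*)$ be points of the tangency orbit inside the bidisc. Write the transition between them as $(u^*+x,y)\mapsto(\hat u,\hat v)(t,x,y)$. Since it is a diffeomorphism with a tangency, $\partial_y\hat u\ne0$ at the origin. So $\{\hat u=0\}$ is a graph $y=H_0(t,x)$. The tangency is quadratic and unfolds generically, which means that $H_0$ satisfies the conditions of Lemma~\ref{rescale}.

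The point $(u^*+x,y)$ returns with first coordinate $u^*+x'$ if $\hat u=U_n(t,\hat v,u^*+x')$. Solve this equation for $y$, and use the coordinate $\xi=y-V_n(t,v^*,u^*+x)$. The result is
\[
\xi=H(t,x,x')=H_0(t,x)+O(\omega),\qquad|\partial_{x'}H|\ge{\rm const}\cdot(|\sigma|+\eta)^{-n}.
\]
Apply Lemma~\ref{rescale} with $x$ as its second variable, the errors now tending to zero as $n\to\infty$. The base point and $\theta\asymp w$ are $O(\omega)$. For bounded $A,X,X'$ we thus have $t,x,y=O(\omega)$, and so $\hat v-v^*=O(\omega)$. At the return,
\[
\xi'=V_n(t,\hat v,u^*+x')-V_n(t,v^*,u^*+x')=O(\omega(|\lambda|+\eta)^n)=o(\theta w)
\]
by \eqref{diss}. For large $n$, the chart \eqref{chart} therefore conjugates the return maps to a family in $\HH_\delta$, and Theorem~\ref{model} applies. As $n\to\infty$, the parameters tend to $0$ and the image of $R$ shrinks to $(u^*,0)$. A fixed iterate of $\varphi_t$ carries this image to the required disc $D\subset U$.
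\end{proof}

\begin{proof}[Proof of Corollary~\ref{henon}]
For $0<|b|\le\delta/1000$ the H\'enon family, with parameter $a$, belongs to $\HH_\delta$. Take $a$ from Theorem~\ref{model}. For a bounded forward orbit, $S=\limsup|x_n|$ satisfies $S^2\le a+(1+|b|)S$, so eventually $|x_n|\le3$. If $|x_n|<1.9$ at some later time, the next iterate lies in $R$. Otherwise the orbit converges to a saddle, as in (S). The stable manifold of this saddle has zero area, and so do all preimages of the exceptional set in $R$.
\end{proof}

\end{document}
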